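\documentclass[11pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}

\DeclareMathOperator*{\EE}{E}
\newcommand{\bits}{\{0,1\}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\title{Superlinear Lower Bounds for Pseudorandom Generators\\ from One-Way Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of fully black-box constructions of a pseudorandom
generator from an arbitrary one-way function on $n$ bits.

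We prove that the seed of every such construction has length
$\Omega(n^{4/3})$, even if the generator makes any polynomial number of
adaptive calls and stretches by one bit. To our knowledge, no superlinear
bound was known.

Next, we prove that the generator makes $\Omega(n^{4/3}/\log n)$ calls.
The previous bound was $\Omega(n/\log n)$, due to Holenstein and Sinha
(FOCS, 2012). Both of our bounds exceed the cost of known constructions
from regular one-way functions by a polynomial factor.

We also show that the seed stays polynomially superlinear if the one-way
function has security $2^{n^\alpha}$, for any constant $\alpha<1$.
\end{abstract}

\section{Introduction}

\paragraph*{Motivation and previous work}
Håstad, Impagliazzo, Levin and Luby \cite{HILL99} showed that any one-way
function $f:\bits^n\to\bits^n$ gives a pseudorandom generator. The main
measures of the cost of such a construction are the seed length and the
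number of calls to $f$. After the work of Haitner, Reingold and Vadhan
\cite{HRV10}, Vadhan and Zheng \cite{VZ12}, and Mazor and Pass \cite{MP23},
both stand at $n^3$ up to logarithmic factors.

Much less suffices if $f$ has more structure. If $f$ is \emph{regular},
i.e., all its images have the same number of preimages, then
$\tilde O(n)$ seed bits and $\tilde O(n)$ calls are enough
\cite{GKL93,HHR06a,YLW13}. A seed of length $\tilde O(n)$ is also enough if
$f$ is weakly regular \cite{YGLW15} or exponentially hard \cite{HHR06b}.
It has been open whether every one-way function allows the same efficiency.

Few lower bounds are known. Gennaro, Gertner, Katz and Trevisan
\cite{GGKT05} proved that a stretch of $t$ bits needs $\Omega(t/\log n)$
calls. Holenstein and Sinha \cite{HS12} asked for the minimum seed length
and the minimum number of calls, and proved that $\Omega(n/\log n)$ calls
are needed for one bit of stretch. Their proof is the motivating
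application of the polynomial upper tail bound of Hązła and Holenstein
\cite{HH15}. It applies to regular functions as well, and for those it is
tight. Chen, Göös, Vadhan and Zhang \cite{CGVZ18} proved a quadratic query
bound for entropy flattening. This is one step of the known constructions,
but a construction need not use it. We know of no earlier superlinear bound
on either measure for unrestricted constructions with one bit of stretch.

\paragraph*{Our contributions}
We show that nearly linear efficiency is impossible. Every fully black-box
construction has seed length $\Omega(n^{4/3})$ and makes
$\Omega(n^{4/3}/\log n)$ calls (Theorem~\ref{thm:main} and
Corollary~\ref{cor:main}). This separates general one-way functions from
regular ones. If the reduction may assume security $2^{n^\alpha}$ with
$\frac13\le\alpha<1$, the seed length is still $\Omega(n^{(3-\alpha)/2})$.
Hence the exponential hardness in \cite{HHR06b} cannot be relaxed to
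hardness of this form.

The proof builds a distinguisher whose answers hardly depend on the
preimages of any one image of $f$. It has three parts.

First, we give a general way to turn a weighted count into a test with this
property (Theorem~\ref{thm:stable}). Second, we verify the hypothesis of
that theorem when the seed is short or the calls are few
(Lemma~\ref{lem:tame}). In the latter case we use the moment argument of
\cite{HH15}.

The test has to pay for certain calls of the generator, which we call
\emph{exposed}. In the third part we let the images of $f$ merge
continuously, and show that exposed calls force the entropy loss of the
generator to grow (Theorem~\ref{thm:exposed}). At some moment of this
process the loss exceeds the payment, and the generator is broken.

The idea of an oracle that breaks a construction but refuses unsafe
queries, and of analysing it by a local change of $f$, comes from
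\cite{Sim98,HH09,HS12}. As in the first theorem of \cite{HS12}, the
construction calls $f$ on one input length, and the reduction has no advice
that depends on its oracles. The gap between $n^{4/3}$ and $n^3$ remains open.

\paragraph*{Notation}
We write $\log$ for the binary and $\ln$ for the natural logarithm, and
$a\leftarrow A$ for a uniform choice from a finite set. Constants in
asymptotic notation depend only on the constants $c$ and $\alpha$ of
Theorem~\ref{thm:main}, and $n$ is large in terms of them.

\section{Black-Box Constructions and a Simple Attack}

\begin{definition}
Let $n,s,N,q$ be positive integers. An \emph{$(n,s,N,q)$-construction} is a
pair of oracle algorithms $(G,R)$ as follows. For $f:\bits^n\to\bits^n$,
the generator $G^f:\bits^s\to\bits^{s+1}$ makes at most $N$ calls to $f$.
The randomized reduction $R$ makes at most $q$ oracle queries. For every $f$
and every $B:\bits^{s+1}\to\bits$ with \emph{advantage}
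\[
\Pr_{z\leftarrow\bits^s}[B(G^f(z))=1]-\Pr_{w\leftarrow\bits^{s+1}}[B(w)=1]
\ge\frac1{400s}\;,
\]
$R^{f,B}(f(x))$ is a preimage of $f(x)$ with probability at least $1/q$,
over $x\leftarrow\bits^n$ and the coins of $R$.
\end{definition}

Both algorithms may be adaptive and computationally unbounded. A generator
with larger stretch is covered by truncating its output. Our main theorem is:

\begin{theorem}\label{thm:main}
Let $c\ge1$ and $\alpha\in[\frac13,1)$. There is $\gamma>0$ such that, for
all large $n$, every $(n,s,N,q)$-construction with $s,N\le n^c$ and
$n\le q\le2^{n^\alpha}$ satisfies
\[
\min(s,\;N\log q)\ge\gamma\, n^{(3-\alpha)/2}\;.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
No security parameter restricted fully black-box construction (in the sense
of \cite{HS12}) of a pseudorandom generator from an arbitrary one-way
function has seed length $o(n^{4/3})$ or makes $o(n^{4/3}/\log n)$ calls.
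\end{corollary}
\begin{proof}
Otherwise we can choose a superpolynomial $q\le2^{n^{1/3}}$ with
$\min(s,N\log q)=o(n^{4/3})$. By Theorem~\ref{thm:main} with
$\alpha=\frac13$, for every large $n$ there are $f$ and $B$ with advantage
at least $1/(400s)$ on which the reduction succeeds with probability less
than $1/q$.
\end{proof}

The rest of the paper proves Theorem~\ref{thm:main}. We set
\begin{gather*}
\sigma:=n^\alpha,\qquad
\ell:=\Big\lceil\frac{4(c+2)}{1-\alpha}\Big\rceil,\qquad
h:=\Big\lfloor\frac n{6\ell}\Big\rfloor,\qquad
T:=\Big\lfloor\sqrt{\frac n{300\,\ell\sigma}}\Big\rfloor,\\
\beta:=2^{-5\sigma},\qquad D:=\lceil2^{3\sigma}\rceil,\qquad
\Gamma:=2^{\lfloor n/6\rfloor},\qquad \Lambda:=Tn/8,\qquad
\theta_0:=n^{-(1-\alpha)/4}.
\end{gather*}
We have $T\to\infty$, $T\le\sigma$ and $10\sigma T^2\le h/4$. Therefore
\begin{gather}
N\beta\le\tfrac1{1000},\qquad 4\beta2^TD\le\tfrac1{100},\qquad
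1/\Gamma\le\beta^{2T+2},\label{eq:par1}\\
\Gamma^{-T}2^\Lambda<2^{-h/4}\le\beta^{T(T+1)}.\label{eq:par2}
\end{gather}
Since $Tn=\Theta(n^{(3-\alpha)/2})$, it suffices to derive a contradiction
from a construction with
\begin{equation}\label{eq:assume}
\min(s,\;N\log q)\le\gamma_0Tn\;,
\end{equation}
where $\gamma_0>0$ is a small enough constant. We fix such a construction,
and assume without loss of generality that $G$ always makes exactly $N$
distinct calls.

\subsection{Random functions}

All our functions have the following form. Let $\cY$ be a set of at least
two \emph{cells}, with a distribution $p$ such that $p_y\ge2^{-n/3}$ for
all $y$. Choose $\phi:\bits^n\to\cY$ with independent values distributed
according to $p$. Choose independent \emph{names}
$\nu(y)\leftarrow\bits^n$, and let $f:=\nu\circ\phi$.

The $N$ cells met by $G^f(z)$ are independent samples from $p$, and they
are independent of $z$ and $\nu$. In particular, conditioned on their being
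distinct, the $N$ answers are uniform and independent of $z$.

A \emph{line} is a pair $(g,y)$ with $y\in\cY$ and
$g:\bits^n\to\cY\setminus\{y\}$. Given a line, $F\subseteq\bits^n$ denotes
a random set that contains each input independently with probability $p_y$.
The function $g^F$ equals $y$ on $F$ and $g$ elsewhere.

\begin{lemma}\label{lem:line}
Let $B$ be determined by $\nu$, $\phi$ and independent coins. Consider the
experiment in which $y$ is drawn from $p$, the values of $g$ are drawn
independently from $p$ conditioned on differing from $y$, and $\phi:=g^F$.
The probability that $R^{f,B}$ inverts $f$ is at most $2^{-n/3}$ plus the
probability that $R^{f,B}(\nu(y))\in F$ in this experiment.
\end{lemma}
\begin{proof}
In the experiment $\phi$ has the right distribution and is independent of
$y$. With respect to this law, the pair $(\phi,\phi(x))$ for a uniform $x$
has density $|\phi^{-1}(y)|/(2^np_y)$. The variance of the density is at
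most $2^{-2n/3}$, so the statistical distance is at most $2^{-n/3}/2$. Two
names coincide with probability at most $2^{-n/3}/2$. If none do, then
$f^{-1}(\nu(y))=F$.
\end{proof}

\subsection{Functions with a small range}

We start with a simple attack, an adaptation of the distinguisher for
degenerate functions in \cite{HS12}. For $v\in(\bits^n)^N$, let $G(z;v)$ be
the output of $G$ on the seed $z$ when its $i$-th call is answered by
$v_i$. Let $K:=1000N^2q^2$ and $\Lambda_0:=N\log K+10=O(N\log q)$. We call
$(z,v)$ \emph{admissible} if at most $2^{\Lambda_0}$ seeds $z'$ satisfy
$G(z';v)=G(z;v)$.

\begin{lemma}\label{lem:admissible}
A uniform pair $(z,v)$ is admissible with probability at least $0.99$.
\end{lemma}
\begin{proof}
Suppose not, and let $p$ be uniform on $K$ cells. Let $B$ accept the strings
$G(z;v)$ for which $(z,v)$ is inadmissible and $v\in\nu(\cY)^N$. Each $v$
contributes at most $2^{s-\Lambda_0}$ strings, so $B$ accepts at most a
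$2^{-11}$ fraction of all strings. It accepts $G^f(z)$ with probability at
least $0.01-N^2/K$.

Thus the expected advantage is at least $1/200$, and the advantage is at
least $1/400$ with probability at least $1/400$. So $R$ inverts with
probability at least $1/(400q)$.

However, $B$ depends only on the names. In the experiment of
Lemma~\ref{lem:line}, run $R$ with the oracle $\nu\circ g$ in place of $f$.
Unless $F$ contains a query or the output of this execution, the real
execution is the same and fails. So $R$ inverts with probability at most
$2^{-n/3}+(q+1)/K<1/(400q)$, a contradiction.
\end{proof}

\section{Stable Tests}

In this section we construct tests that are nearly constant on lines. The
generator plays no role here. From now on $p_y\le1/\Gamma$ for all cells,
and in this section we use only this bound and (\ref{eq:par1}).

\begin{definition}
A \emph{certificate system} is a finite set $\cC$ of \emph{certificates}.
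Each $C\in\cC$ has a weight $\mu(C)>0$ and at most $N$ pairs
$(x,y)\in\bits^n\times\cY$ with distinct cells. Each pair is marked
\emph{hard} or \emph{soft}. Different certificates may have the same pairs.

For every cell $y$ we require an injection $C\mapsto C-y$ from the
certificates that have a soft pair with cell $y$ into $\cC$. The
certificate $C-y$ has exactly the other pairs of $C$, with the same marks,
and
\[
\mu(C-y)=\beta^{-2}p_y\,\mu(C)\;.
\]
\end{definition}

The letter $A$ always denotes a sequence of distinct cells, and $Ay$ is $A$
followed by $y$. An \emph{extension} of $A$ is a longer sequence that
starts with $A$.

A certificate \emph{matches} $A$ if it has a pair for every cell of $A$,
and the pair for the first cell (if there is one) is hard. It is
\emph{$A$-open in $\phi$} if it matches $A$ and $\phi(x)=y$ for all of its
pairs $(x,y)$ with $y\notin A$. We let
\[
p_A:=\prod_{y\in A}p_y\;,\qquad
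U_A(\phi):=\sum_{C\text{ is $A$-open in }\phi}\mu(C)\;,\qquad
Z_A(\phi):=p_AU_A(\phi)\;.
\]
So $Z_\emptyset(\phi)$ is the weight of the certificates that agree with
$\phi$. Roughly, $Z_A(\phi)$ is the expected weight of those that also
match $A$, after the preimages of the cells of $A$ are resampled.

\begin{theorem}\label{thm:stable}
For every certificate system and every $M>0$ there are sets
$\cB_0\subseteq\dots\subseteq\cB_D$ of functions $\bits^n\to\cY$ such that:
\begin{enumerate}
\item If $\phi\in\cB_D$, then $Z_\emptyset(\phi)\ge0.99M$.
\item Suppose that some certificates of total weight at least $M$ are
$\emptyset$-open in $\phi$, and that $Z_A(\phi)<\frac12\beta^{T(T+1)}M$
whenever $1\le|A|<T$ and one of them matches $A$. Then $\phi\in\cB_0$.
\item Let $(g,y)$ be a line with $Z_A(g)<\beta^{T(T+1)}M$ for all $A$ of
length $T$. Then there is at most one $t$ with
$\beta<\Pr_F[g^F\in\cB_t]<1-\beta$.
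\end{enumerate}
\end{theorem}

We define a test for every sequence $A$ of length less than $T$. It looks
for a large family of $A$-open certificates in which each extension that
passes its own test has little weight. If the preimages of a cell $y$ often
contribute much to such a family, then $Ay$ passes its test, and the
contribution is not allowed.

For $0\le i\le T$ let
\[
D_i:=2^iD\;,\qquad\delta_i:=\beta^{2i+1}\;,\qquad M_i:=\beta^{i(i+1)}M\;,
\]
so that $M_{i+1}=\beta\delta_iM_i$. For $\omega:\cC\to\mathbb R_{\ge0}$,
let $|\omega|$ be the sum of its values, and let $\omega[A]$ be the sum
over the certificates that match $A$.

\begin{definition}
We define sets $\cB(A,t)$, for $i:=|A|<T$ and integers $0\le t\le D_i$, by
downward induction on $i$. We let $\phi\in\cB(A,t)$ if there is a
\emph{witness} $\omega:\cC\to\mathbb R_{\ge0}$, supported on certificates
that are $A$-open in $\phi$, such that:
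\begin{itemize}
\item[(W1)] $\omega(C)\le p_A\,\mu(C)$ for all $C$.
\item[(W2)] $|\omega|\ge(1-4\beta t)M_i$.
\item[(W3)] $\omega[A']\le\beta^jM_i$ for every extension $A'$ of $A$, of
length $i+j<T$, such that $\phi\in\cB(A',D_{i+j}-t)$.
\end{itemize}
\end{definition}

By scaling a witness down we can always get equality in (W2). Downward
induction shows that $\cB(A,t)$ grows with $t$, since (W2) and (W3) both
get weaker. The following lemma is proved in Section~\ref{sec:absorb}.

\begin{lemma}\label{lem:absorb}
Let $(g,y)$ be a line as in Theorem~\ref{thm:stable}.3, let $i=|A|<T$ and
let $0\le t<D_i$. If $\Pr_F[g^F\in\cB(A,t)]\ge\delta_i$, then
$\Pr_F[g^F\in\cB(A,t+1)]\ge1-\delta_i$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $\cB_t:=\cB(\emptyset,t)$. By (W1), (W2) and (\ref{eq:par1}),
$\phi\in\cB(A,t)$ implies $Z_A(\phi)\ge0.99M_{|A|}$. This gives the first
statement. For the second, let $\omega$ be $\mu$ restricted to the given
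certificates. By the same implication, no nonempty $A$ with $\omega[A]>0$
has $\phi\in\cB(A,D_{|A|})$, so (W3) holds. For the third, consider the
least $t$ with $\Pr_F[g^F\in\cB_t]\ge\beta=\delta_0$, if there is one. By
Lemma~\ref{lem:absorb}, the probability is at least $1-\beta$ for all
larger $t$.
\end{proof}

\subsection{The inductive argument}\label{sec:absorb}

We prove Lemma~\ref{lem:absorb} by downward induction on $i$. Fix $A$ and
$t$. Call an extension $A'$ of $A$ with $|A'|<T$ \emph{blocked} if
\[
\Pr_F\big[g^F\in\cB(A',D_{|A'|}-t-1)\big]\ge\delta_{|A'|}\;.
\]
We first show that it is enough to find a family that does not depend on $F$.

\begin{claim}\label{cl:base}
Let $A^*$ be $A$ or an extension of $A$, of length $k<T$. Let
$\omega\le p_{A^*}\mu$ be nonnegative and supported on certificates that are
$A^*$-open in $g$. Suppose that $|\omega|\ge(1-4\beta t-3\beta)M_k$, and that
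$\omega[A']\le\beta^jM_k$ for every blocked extension $A'$ of $A^*$ of
length $k+j$. Then $\Pr_F[g^F\in\cB(A^*,t+1)]\ge1-\delta_k$.
\end{claim}
\begin{proof}
We may assume $|\omega|\le M_k$. A certificate matches at most $N^j$
extensions of $A^*$ of length $k+j$. Hence at most $(N/\beta)^j$ of them
have $\omega[A']>\beta^jM_k$, and these are not blocked. So $\omega$
violates (W3) for $g^F$ and $t+1$ with probability at most
\[
\sum_{j\ge1}(N/\beta)^j\beta^{2j}\delta_k\le\delta_k/2\;.
\]
A certificate in the support of $\omega$ is $A^*$-open in $g^F$ unless $F$
contains one of its inputs, which has probability at most $Np_y$. Set
$\omega$ to zero on the certificates for which this happens. By Markov's
inequality we lose more than $\beta M_k$ with probability at most
$Np_y/\beta\le N\beta^{2T+1}\le\delta_k/2$. If neither of the two events
occurs, we are left with a witness.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
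Let $\cE$ be the event $g^F\in\cB(A,t)$. For each $F$ in $\cE$ choose a
witness $\omega_F$ with equality in (W2), and let
$\bar\omega:=\EE[\omega_F\mid\cE]$.

Let $A'$ be blocked, of length $i+j$. By the inductive assumption,
$g^F\in\cB(A',D_{i+j}-t)$ except with probability $\delta_{i+j}$. Using
(W3) and $\Pr[\cE]\ge\delta_i$, we get
\begin{equation}\label{eq:blocked}
\bar\omega[A']\le\Big(\beta^j+\frac{\delta_{i+j}}{\delta_i}\Big)M_i
\le(1+\beta)\beta^jM_i\;.
\end{equation}

Write $\bar\omega=\omega_0+\omega_1+\omega_2$ by dividing its support into
three classes:
\begin{itemize}
\item $\omega_0$: either $y\in A$, or $C$ has no pair with cell $y$. Then
$C$ is $A$-open in $g$.
\item $\omega_1$: $y\notin A$ and $C$ matches $Ay$. Then $C$ is $Ay$-open
in $g$.
\item $\omega_2$: $A$ is empty and $C$ has a soft pair with cell $y$. Then
$C-y$ is $\emptyset$-open in $g$.
\end{itemize}
In the last two classes $C$ has a pair $(x,y)$, and $\omega_F(C)=0$ unless
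$x\in F$. Hence
\begin{equation}\label{eq:fresh}
\omega_1,\;\omega_2\le p_A\,p_y\,\mu/\delta_i\;.
\end{equation}

We claim that $|\omega_1|\le2\beta M_i$. Suppose not, and let
$\omega':=(M_{i+1}/|\omega_1|)\,\omega_1$. Then $|\omega'|=M_{i+1}$, and
$\omega'\le\frac{\delta_i}2\omega_1\le p_{Ay}\,\mu$ by (\ref{eq:fresh}).
If $i+1=T$, this gives $Z_{Ay}(g)\ge M_T$, contrary to the assumption on
the line. Let $i+1<T$. By (\ref{eq:blocked}), a blocked extension $A'$ of
$Ay$ of length $i+1+j$ has
\[
\omega'[A']\le\tfrac{\delta_i}2\cdot2\beta^{j+1}M_i=\beta^jM_{i+1}\;.
\]
By Claim~\ref{cl:base}, $g^F\in\cB(Ay,t+1)$ with probability at least
$1-\delta_{i+1}$. Since $t+1\le D_i\le D_{i+1}-t-1$, the sequence $Ay$ is
blocked. But then (\ref{eq:blocked}) gives
$|\omega_1|=\bar\omega[Ay]\le2\beta M_i$, a contradiction.

Finally, obtain $\omega_2^-$ from $\omega_2$ by moving the value at each
$C$ to $C-y$. If $\omega_2\ne0$ then $i=0$, and (\ref{eq:fresh}) gives
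$\omega_2^-(C-y)\le p_y\mu(C)/\beta=\beta\mu(C-y)$. Let
\[
\omega:=\frac{\omega_0+\omega_2^-}{1+\beta}\;.
\]
Then $\omega\le p_A\mu$, its support is $A$-open in $g$, and
$|\omega|\ge(1-4\beta t-3\beta)M_i$. Every sequence matched by $C-y$ is
matched by $C$. So (\ref{eq:blocked}) gives $\omega[A']\le\beta^jM_i$ for
all blocked $A'$ of length $i+j$. Claim~\ref{cl:base} with $A^*=A$ finishes
the proof.
\end{proof}

\section{Polynomial Concentration}

We now attach certificate systems to the generator and use
(\ref{eq:assume}) to bound their weights. In this section the cells, $p$
and $\nu$ are fixed.

A \emph{transcript} is a tuple $\tau=(z,y_1,\dots,y_N)$ of a seed and $N$
cells. Answering the $i$-th call by $\nu(y_i)$ determines the calls
$x_1,\dots,x_N$ and the output of $\tau$. The transcript is \emph{valid} if
its cells are distinct and $(z,(\nu(y_1),\dots,\nu(y_N)))$ is admissible.
It is a \emph{run} of $\phi$ if $\phi(x_i)=y_i$ for all $i$. Each seed has
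exactly one run.

\begin{definition}
A certificate in $\cC_w$ is a valid transcript with output $w$ in which
each call is marked hard, soft or \emph{erased}. Its pairs are the
$(x_i,y_i)$ that are not erased. Its weight is the product over the calls
of $1$ for a hard call, $\beta^3$ for a soft call and $\beta p_{y_i}$ for an
erased call.
\end{definition}

This is a certificate system: $C-y$ is obtained by erasing the soft call
with cell $y$. We denote its counts by $U_{w,A}$ and $Z_{w,A}$.

\begin{lemma}\label{lem:mass}
For all $\phi$ and $A$ we have $\sum_wU_{w,A}(\phi)\le1.01\,N^{|A|}2^s$.
Consequently, for all $i$,
\[
\sum_w\sum_{|A|=i}Z_{w,A}(\phi)\le1.01\,N^i2^s\;.
\]
\end{lemma}
\begin{proof}
Fix the seed and the positions of the cells of $A$, and choose the cells
and marks in order. At a position of $A$ the choices have total weight
$1+\beta^3$. At any other position $i$, either the cell is $\phi(x_i)$ or
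the call is erased, so the total is at most $1+\beta^3+\beta$. Now use
$(1+2\beta)^N\le1.01$ and $\sum_{|A|=i}p_A\le1$.
\end{proof}

We call $\phi$ \emph{tame} if $U_{w,A}(\phi)\le2^\Lambda$ for all $w$ and
all $A$ with $|A|\le T$.

\begin{lemma}\label{lem:tame}
Let the values of $\phi$ be independent samples from any distribution $p'$
on $\cY$. Then $\phi$ is tame with probability at least $1-2^{-n}$.
\end{lemma}
\begin{proof}
If $s\le\gamma_0Tn$, then every $\phi$ is tame by Lemma~\ref{lem:mass}. So
assume $N\log q\le\gamma_0Tn$.

Fix $w$ and $A$, and write $U_{w,A}=\sum_C\mu(C)I_C$, where $I_C$ indicates
that $C$ is $A$-open. Let $m:=s+1+nT+n$. As in the growth boundedness
argument of \cite{HH15}, we bound the $m$-th moment one factor at a time.

Condition on $I_{C_1}=\dots=I_{C_k}=1$, where $k<m$. This fixes at most
$mN$ values of $\phi$ and leaves the others independent. Let $H$ consist of
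these values and the cells of $A$. The calls of a transcript have distinct
inputs. Therefore, summed over all markings, a transcript with cells
$y_1,\dots,y_N$ contributes at most
\[
\prod_{i=1}^N\big(2p'_{y_i}+2\cdot\one[y_i\in H]+p_{y_i}\big)
\]
to the conditional expectation of $U_{w,A}$. For each choice of the cells,
at most $2^{\Lambda_0}$ seeds give a valid transcript with output $w$. So
the conditional expectation is at most
\[
U^*:=2^{\Lambda_0}(3+2T+2mN)^N=2^{O(N\log q)}\;.
\]
By induction $\EE[U_{w,A}^m]\le(U^*)^m$, and by Markov's inequality
$\Pr[U_{w,A}\ge2U^*]\le2^{-m}$. There are at most $2^{s+1+nT}$ pairs
$(w,A)$, and $2U^*\le2^\Lambda$ if $\gamma_0$ is small enough.
\end{proof}

\section{Counting Exposed Cells}

\paragraph*{Overview and our result}
We now choose the distribution $p$, depending on a parameter
$\theta\in[\theta_0,2\theta_0]$. There are $\Gamma$ \emph{groups}. Each gets
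an independent \emph{level}, distributed as the minimum of $\ell$ and a
Poisson variable with mean $\theta$. A group of level $j$ consists of
$2^{(\ell-j)h}$ cells, each of probability $2^{-(\ell-j)h}/\Gamma$. Thus
$2^{-n/3}\le p_y\le1/\Gamma$, and increasing $\theta$ merges cells.

Let $\pi_j$ be the probability of level $j$. We have
$\pi_j\ge n^{-O(1)}$ for all $j$, and $N\pi_\ell\le N\theta^\ell\le1/n$.
So the generator is unlikely to meet a cell of the largest size. This is why
the constructions of \cite{YGLW15} do not apply with $N$ calls.

From now on, probabilities are over the levels, $\nu$, $\phi$ and a uniform
seed, and \emph{the run} means the run of this seed. By
Lemma~\ref{lem:admissible} it is valid with probability at least $0.98$.

Let $S_w$ be the number of valid runs with output $w$, and let
$\psi(r):=r\ln r$, with $\psi(0)=0$. The \emph{loss} of the generator is
\[
L(\theta):=2^{-s}\EE\Big[\sum_w\psi(S_w)\Big]\in[0,s]\;.
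\]
This is the expectation of $\ln S_w$ for the output $w$ of the run, where
an invalid run contributes zero.

\begin{definition}
Let $\tau$ be a valid run with output $w$, and let $y$ be one of its cells.
Let $V_y(\tau):=\sum_AZ_{w,A}(\phi)$, where $A$ ranges over the sequences
of fewer than $T$ cells of $\tau$ that start with $y$. The cell $y$ is
\emph{exposed} in $\tau$ if $V_y(\tau)\ge2^{-h/2}S_w$. We let $u(\tau)$ be
the number of exposed cells, and $u(\tau):=0$ for invalid runs.
\end{definition}

We write $u$ for the number of exposed cells of the run.

\begin{theorem}\label{thm:exposed}
There is $\theta\in[\theta_0,2\theta_0]$ such that
\[
\EE[u]\le O\Big(\frac{\log n}{\theta_0n}\Big)\,\big(1+L(\theta)\big)\;.
\]
\end{theorem}

The reason is that raising the level of an exposed cell multiplies $V_y$ by
about $2^h$, while $V_y$ is rarely much larger than $S_w$. So $S_w$ has to
grow.

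\paragraph*{Proofs}
The next lemma makes this precise. We prove it in Section~\ref{sec:coupling}.

\begin{lemma}\label{lem:derivative}
For all $\theta\in[\theta_0,2\theta_0]$ we have
$\EE[u]\le6L'(\theta)/h+2/n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:exposed}]
By the mean value theorem for $\ln(1+L)$, some $\theta$ in the interval has
$L'(\theta)\le(1+L(\theta))\ln(1+s)/\theta_0$. Apply
Lemma~\ref{lem:derivative}.
\end{proof}

\subsection{The coupling argument}\label{sec:coupling}

By \emph{experiment $j$} we mean that the first group is conditioned to
have level $j$. Let $L_j$ be the loss in this experiment. The levels are
independent and the groups play symmetric roles, so differentiating as in
the Margulis--Russo formula gives
\begin{equation}\label{eq:russo}
L'(\theta)=\Gamma\sum_{j<\ell}\pi_j\,(L_{j+1}-L_j)\;.
\end{equation}
Call a quantity \emph{tiny} if its absolute value is at most
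$2^{-\Omega(n)}/\Gamma$.

We couple the experiments $0,\dots,\ell$. They share the seed, the levels
and names of the other groups, the set $X$ of inputs mapped to the first
group, and $\phi$ outside $X$. These data determine whether the run makes a
call in $X$, and also the first such call $x^*$.

If $x^*$ exists, we identify the cells $\phi(x^*)$ of all the experiments,
call this cell $y$, and give it a common name. In experiment $j$, its
preimage $F_j$ contains $x^*$, and contains each other element of $X$
independently with probability $2^{-(\ell-j)h}$. We couple these sets so
that $F_0\subseteq\dots\subseteq F_\ell$. The rest of each experiment is
sampled from its conditional distribution.

Let $\cE$ be the event that the run is valid and makes exactly one call in
$X$. This event is the same in all experiments, and on it so are the run
$\tau$ and its output $w$. We have $\Pr[\cE]\le N/\Gamma$. Two or more
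calls in $X$ have probability at most $N^2/\Gamma^2$, which is tiny.

On $\cE$, let $S_j$ and $V_j$ be the values of $S_w$ and $V_y(\tau)$ in
experiment $j$. Define $S_j^\circ$ and $V_j^\circ$ in the same way, but
count only transcripts that contain no cell of the first group other than
$y$. Then
\begin{equation}\label{eq:monotone}
S^\circ_{j+1}\ge S^\circ_j\qquad\text{and}\qquad
V^\circ_{j+1}=2^hV^\circ_j\;.
\end{equation}
The first relation holds because the $F_j$ are nested. For the second, note
that every sequence $A$ in the sum contains $y$. So the $A$-open
certificates that are counted, and their weights, do not depend on $j$,
while $p_A$ is multiplied by $2^h$.

\begin{claim}\label{cl:typical}
Outside an event of tiny probability, $\cE$ implies that for all $j$
\[
S_j^\circ\ge(1-\Gamma^{-0.4})S_j\;,\qquad V_j^\circ\ge V_j/2\;,\qquad
V_j\le2^{h/4}S_j\;.
\]
\end{claim}
\begin{proof}
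Consider experiment $j$ and condition on the levels. By a Chernoff bound,
we may assume that at least $\Gamma^{0.9}$ groups have level $j$.

For distinct cells $a,b$ in groups of level $j$, let $\eta(a,b):=0$ unless
the run $\tau$ is valid and contains $a$. In that case, let $\eta(a,b)$ be
the fraction of $S_w$ that comes from runs containing $b$, plus the
fraction of $V_a(\tau)$ that comes from transcripts containing $b$. A
transcript has $N$ cells, so $\sum_{a,b}\eta(a,b)\le2N^2$.

The distribution of $(\nu,\phi)$ is invariant under permutations of these
cells, and $\eta$ does not refer to the groups. Hence $\EE[\eta(a,b)]$ is
the same for all pairs. At most a $\Gamma^{-1.8}$ fraction of the pairs lie
in the first group. So the sum of $\eta$ over those pairs exceeds
$\Gamma^{-0.4}$ with probability at most $2N^2\Gamma^{-1.4}$, which is
tiny. This gives the first two inequalities.

For the third, note that at most $S_w$ valid runs with output $w$ contain
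the cells of a given $A$. By Lemma~\ref{lem:mass} we always have
\[
\sum_w\;\sum_{\substack{\tau\text{ valid run}\\\text{with output }w}}\;
\sum_{a\in\tau}\frac{V_a(\tau)}{S_w}
\le\sum_w\sum_{1\le|A|<T}Z_{w,A}(\phi)\le2TN^T2^s\;.
\]
Thus, without conditioning, the expected number of cells $a$ such that the
run is valid, contains $a$ and has $V_a(\tau)>2^{h/4}S_w$ is at most
$2TN^T2^{-h/4}=2^{-\Omega(n)}$. By the symmetry of the groups, the
probability that the first group has such a cell in experiment $j$ is at
most $2^{-\Omega(n)}/(\Gamma\pi_j)$, which is tiny.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:derivative}]
For $0\le\lambda<S$ let
\[
\chi(\lambda,S):=\frac{\psi(S)-\psi(\lambda)}{S-\lambda}
=1+\int_0^1\ln\big((1-r)\lambda+rS\big)\,\mathrm dr\;.
\]
The integral shows that, for $\lambda<S'\le S$,
\begin{equation}\label{eq:chi}
\ln S\le\chi(\lambda,S)\le1+\ln S\;,\qquad
0\le\chi(\lambda,S)-\chi(\lambda,S')\le\ln(S/S')\;.
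\end{equation}

Let $\lambda_w$ be the number of valid runs with output $w$ that make no
call in $X$. It does not depend on $j$, and on $\cE$ we have
$\lambda_w<S_0^\circ$. Divide $\psi(S_w)-\psi(\lambda_w)$ equally among the
other $S_w-\lambda_w$ valid runs with output $w$. Each of them gets
$\chi(\lambda_w,S_w)\in[0,s+1]$. By Claim~\ref{cl:typical} and
(\ref{eq:chi}), up to a tiny error,
\[
L_j=2^{-s}\EE\Big[\sum_w\psi(\lambda_w)\Big]
+\EE\big[\one_\cE\,\chi(\lambda_w,S_j^\circ)\big]\;.
\]

The first term does not depend on $j$. By (\ref{eq:monotone}), the variable
in the second term does not decrease with $j$. Suppose that $\cE$ and the
inequalities of Claim~\ref{cl:typical} hold, and that $y$ is exposed in
experiment $j<\ell$. Then
\[
S^\circ_{j+1}\ge\tfrac12S_{j+1}\ge\tfrac12\,2^{-h/4}V^\circ_{j+1}
=\tfrac12\,2^{3h/4}V_j^\circ\ge\tfrac14\,2^{3h/4}V_j
\ge\tfrac14\,2^{h/4}S^\circ_j\;.
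\]
By (\ref{eq:chi}), the variable grows by at least
$(h/4-2)\ln2-1\ge h/6$. Let $e_j$ be the probability that $\cE$ holds and
$y$ is exposed in experiment $j$. We have shown that
$L_{j+1}-L_j\ge he_j/6$, up to a tiny error.

On the other hand, counting exposed cells group by group gives
\[
\EE[u]\le\Gamma\sum_{j<\ell}\pi_je_j+N\pi_\ell+N^3/\Gamma\;.
\]
The lemma follows from (\ref{eq:russo}) and $N\pi_\ell\le1/n$.
\end{proof}

\section{The Distinguisher}

Fix $\theta$ as in Theorem~\ref{thm:exposed}. We will mark the exposed
cells of each run as soft, which costs a factor $\beta^3$ for each of them.
We first show that the loss pays for this.

If $S_w>0$, let $\bar u_w$ be the average of $u(\tau)$ over the valid runs
with output $w$, and let $a_w:=\beta^{3\bar u_w}=2^{-15\sigma\bar u_w}$.
Define
\[
Q_w:=\begin{cases}
a_wS_w&\text{if $S_w>0$ and $a_w\ge2^{-h/8}$,}\\
0&\text{otherwise.}
\end{cases}
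\]
Let $Q:=Q_w$ if the run is valid and has output $w$, and let $Q:=0$ if it
is invalid. With the same convention, the expectation of $\bar u_w$ is
$\EE[u]$.

\begin{lemma}\label{lem:threshold}
There is $\xi\ge1$ such that $\Pr[Q\ge\xi]\ge\frac{0.6}\xi+\frac1{10s}$.
\end{lemma}
\begin{proof}
Suppose not. Since $Q\le2^s$,
\[
\EE[\ln\max(Q,1)]=\int_0^s\Pr[Q\ge e^r]\,\mathrm dr\le0.7\;.
\]
If the run is valid and $\phi$ is tame, then
\[
\ln S_w\le\ln\max(Q,1)+15\sigma\bar u_w\,(1+8\Lambda/h)\;.
\]
This is clear if $Q>0$. If $Q=0$, it follows from $15\sigma\bar u_w>h/8$
and $S_w\le U_{w,\emptyset}(\phi)\le2^\Lambda$. Take expectations and use
Lemma~\ref{lem:tame} and Theorem~\ref{thm:exposed}:
\[
L\le1+O(\sigma T)\EE[u]\le1+O\big(n^{-(1-\alpha)/4}\log n\big)(1+L)\;.
\]
So $L\le2$, and Theorem~\ref{thm:exposed} now gives $\sigma\EE[u]=o(1)$.

By Markov's inequality, with probability at least $0.9$ the run is valid
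and $a_w\ge\frac12$. In this case $Q\ge1$. Indeed, either $S_w\ge2$, or
$\bar u_w$ is an integer and hence zero. So $\xi=1$ has the required
property, a contradiction.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every $w$ and every $M\in\{\xi2^k:0\le k\le s\}$, let $\cB^{w,M}_t$ be
the sets that Theorem~\ref{thm:stable} gives for $\cC_w$. They depend on the
levels and the names, but not on $\phi$. Choose independent
$t(w,M)\leftarrow\{0,\dots,D\}$, and define
\[
B(w)=1\iff\phi\in\cB^{w,M}_{t(w,M)}\text{ for some }M\;.
\]

\emph{The advantage.}
If $B(w)=1$, then $Z_{w,\emptyset}(\phi)\ge0.99\xi$ by
Theorem~\ref{thm:stable}.1. By Lemma~\ref{lem:mass}, $B$ accepts at most a
$0.52/\xi$ fraction of $\bits^{s+1}$.

Suppose that $Q_w\ge\xi$, and choose $M$ with $M\le Q_w<2M$. In each valid
run with output $w$, mark the calls with exposed cells as soft and the
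others as hard. These certificates are $\emptyset$-open. By convexity their
total weight is $\sum_\tau\beta^{3u(\tau)}\ge a_wS_w\ge M$. If one of them
matches $A$ with $1\le|A|<T$, then the first cell of $A$ is not exposed in
its run. So, by (\ref{eq:par2}),
\[
Z_{w,A}(\phi)<2^{-h/2}S_w\le2^{-3h/8}\cdot2M<\tfrac12\beta^{T(T+1)}M\;.
\]
By Theorem~\ref{thm:stable}.2 we have $B(w)=1$.

By Lemma~\ref{lem:threshold}, the expected advantage of $B$ is at least
$1/(10s)$. Hence the advantage is at least $1/(20s)$ with probability at
least $1/(20s)$, and
\begin{equation}\label{eq:lower}
\Pr[R^{f,B}\text{ inverts }f]\ge\frac1{20sq}\ge\frac{2^{-\sigma}}{20s}\;.
\end{equation}

\emph{One-wayness.}
Fix the levels and pass to the experiment of Lemma~\ref{lem:line}. By
Lemma~\ref{lem:tame}, $g$ is tame except with probability $2^{-n}$. Fix
$\nu$, $y$, a tame $g$ and the coins of $R$. For $|A|=T$ and all $w$ and
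$M$, inequality (\ref{eq:par2}) gives
\[
Z_{w,A}(g)\le\Gamma^{-T}2^\Lambda<\beta^{T(T+1)}M\;.
\]
So Theorem~\ref{thm:stable}.3 applies, and each pair $(w,M)$ has at most
one exceptional value of $t$.

Define $B^*$ like $B$, but replace each statement
$g^F\in\cB^{w,M}_{t(w,M)}$ by its more likely truth value over the choice
of $F$, breaking ties in a fixed way. Consider the execution of $R(\nu(y))$
with the oracles $\nu\circ g$ and $B^*$. It does not depend on $F$.

When this execution first queries $B^*$ on $w$, the values $t(w,\cdot)$ are
independent of everything it has seen. So it queries some $w$ for which one
of them is exceptional with probability at most $q(s+1)/D$. Fix values of
$t(\cdot,\cdot)$ for which this does not happen. Over the choice of $F$,
the oracles $B$ and $B^*$ differ on one of its queries with probability at
most $q(s+1)\beta$. The set $F$ contains its output or one of its queries
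to $\nu\circ g$ with probability at most $(q+1)/\Gamma$.

If none of these events occurs, the real execution is the same and its
output is not in $F$. Therefore
\[
\Pr[R^{f,B}\text{ inverts }f]\le2^{-n/3}+2^{-n}
+q(s+1)\Big(\frac1D+\beta\Big)+\frac{q+1}\Gamma=O\big(s\,2^{-2\sigma}\big)\;.
\]
This contradicts (\ref{eq:lower}), so (\ref{eq:assume}) is false.
\end{proof}

\end{document}
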